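\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\qq}{\mathbf{q}}
\newcommand{\XX}{\mathbf{X}}
\newcommand{\YY}{\mathbf{Y}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title{On Vorono\"i cells of Brownian surfaces and the $t_g$-recurrence:\\ short proofs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chapuy showed that the map asymptotics constants $t_g$ obey a recurrence in which one coefficient is a moment of the mass of a Vorono\"i cell in the Brownian surface of genus $g$. We give a short and complete proof of this theorem, in which two elementary injections replace the integrated super-Brownian excursion and the scheme decompositions of the original. We then compute the moment directly, by one Gaussian integration by parts. The computation gives the whole law: in every genus, the masses of the cells of $k$ random points are uniform on the simplex, as Chapuy conjectured.
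\end{abstract}

\section{Introduction and results}

A \emph{map} is a cellular embedding of a finite connected multigraph in a closed oriented surface, taken up to orientation-preserving homeomorphism. A \emph{root} is a distinguished oriented edge. Bender and Canfield~\cite{BC86} proved that for each $g\ge0$ there is $t_g>0$ such that the number of rooted maps of genus $g$ with $n$ edges is
\begin{equation}\label{eq:mgn}
m_g(n)\sim t_g\,n^{5(g-1)/2}\,12^n .
\end{equation}
The rescaled constants $\tau_g=2^{5g-2}\Gamma(\frac{5g-1}{2})t_g$ satisfy the \emph{$t_g$-recurrence}
\begin{equation}\label{eq:tg}
\tau_{g+1}=\frac{(5g+1)(5g-1)}{3}\,\tau_g+\frac12\sum_{h=1}^g\tau_h\tau_{g+1-h}.
\end{equation}
This form of the Painlev\'e~I equation originates in matrix models (see~\cite{LZ}) and has been proved through the KP hierarchy~\cite{GJ,BGR,CC}. We shall not assume it.

Chapuy~\cite{Ch19} found a geometric meaning for the first coefficient in~\eqref{eq:tg}. By a bijection of Tutte, $m_g(n)$ also counts rooted bipartite quadrangulations of genus $g$ with $n$ faces. These have $2n$ edges and $n+2-2g$ vertices. Let $\qq_n$ be a uniform one, with graph distance $d$ and uniform vertex measure $\mu_n$. A \emph{Brownian surface of genus $g$} is any subsequential limit in law $(\qq_\infty,d_\infty,\mu_\infty)$ of $(\qq_n,n^{-1/4}d,\mu_n)$ for the Gromov--Hausdorff--Prokhorov (GHP) topology. The limit is now known to be unique~\cite{BM}, but we do not use this. Given independent points $v_1,\dots,v_k$ of law $\mu_\infty$, the masses of their Vorono\"i cells are
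\[
\YY_g^{(i:k)}=\mu_\infty\{x:\ d_\infty(x,v_i)<d_\infty(x,v_j)\text{ for all }j\ne i\},\qquad 1\le i\le k,
\]
and we write $\XX_g=\YY_g^{(1:2)}$. The main theorem of~\cite{Ch19} is the following.

\begin{thm}[Chapuy]\label{thm:main}
For every $g\ge0$ and every Brownian surface of genus $g$,
\[
\tau_{g+1}=2(5g+1)(5g-1)\,\tau_g\,\EE[\XX_g(1-\XX_g)]+\frac12\sum_{h=1}^g\tau_h\tau_{g+1-h}.
\]
\end{thm}

We prove it in Section~\ref{sec:main}. From~\cite{Ch19} we keep the idea of deleting the root edge of a labelled one-face map and reading the result through Miermont's bijection. The original proof then needs two substantial inputs, and we remove both.
\begin{itemize}
\item Ties between distances must be negligible. In~\cite[Lemma~8]{Ch19} this comes from the convergence of the distance profile in genus $g$, the expression of its limit through the integrated super-Brownian excursion, and the absence of atoms in the latter. We get a quantitative bound from~\eqref{eq:mgn} alone, by adding one vertex and three edges to a map.
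\item A parity constraint must be asymptotically fair. In~\cite[Lemma~11]{Ch19} this is referred to a scheme decomposition and a singularity analysis of labelled two-face maps, which are only sketched. We deduce it from an inequality obtained by adding one edge and two trees.
\end{itemize}

Comparing Theorem~\ref{thm:main} with~\eqref{eq:tg}, Chapuy obtained $\EE[\XX_g(1-\XX_g)]=\frac16$. He asked for a direct derivation of this value, and conjectured the following statement~\cite[Conjecture~4]{Ch19}, which we prove in Section~\ref{sec:k}.

\begin{thm}\label{thm:dir}
For all $g\ge0$ and $k\ge2$, the vector $(\YY_g^{(1:k)},\dots,\YY_g^{(k:k)})$ has the Dirichlet$(1,\dots,1)$ law. In particular, $\XX_g$ is uniform on $[0,1]$.
\end{thm}

This contains the values $\EE[\XX_g(1-\XX_g)]=\frac16$ and $\EE[\YY_g^{(1:3)}\YY_g^{(2:3)}\YY_g^{(3:3)}]=\frac1{60}$ of~\cite[Theorems~2 and~3]{Ch19}. Neither of our theorems is used to prove the other, and together they prove~\eqref{eq:tg}. For a reader who takes~\eqref{eq:tg} as known, Section~\ref{sec:k} is a second proof of Theorem~\ref{thm:main}, with no root-edge decomposition, parity argument or singularity analysis.

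The closest earlier work on Theorem~\ref{thm:dir} is Guitter's computation~\cite{Gu} for $(g,k)=(0,2)$, which is not fully rigorous. For $g=0$, Sun~\cite{Sun} expresses a transform of the law as a sum of integrals, without identifying the law. Like them, we count labelled maps whose faces all have the same minimum. The analogue of Theorem~\ref{thm:dir} for random trees and one-face maps is proved in~\cite{AACFG}. The antecedents of our matrix argument are discussed in Section~\ref{sec:comment}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Fix $g$, a Brownian surface, and a subsequence $\mathcal N$ along which it is the limit. Limits in $n$ are along all integers unless $\mathcal N$ is mentioned. In distances, an edge stands for the set of its two endpoints. Since all rootings of a quadrangulation are equally likely, the root of $\qq_n$ may be treated as a uniform oriented edge.

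\subsection{Classical tools and notation}

\noindent{\bf Miermont's bijection.}
A \emph{labelled map} has integer labels $\ell$ on its vertices, defined up to translation, which differ by at most $1$ along each edge. A corner carries the label of its vertex.

\begin{prop}[{\cite[Section~2, Theorem~4]{Mi}}]\label{prop:bij}
Labelled maps $M$ of genus $g$ with $n\ge1$ edges and $k$ numbered faces are in bijection with bipartite quadrangulations $Q$ of genus $g$ with $n$ faces, equipped with vertices $s_1,\dots,s_k$ and integer delays $\delta_1,\dots,\delta_k$ (up to translation) such that
\begin{equation}\label{eq:delays}
|\delta_i-\delta_j|<d(s_i,s_j),\qquad \delta_i-\delta_j\equiv d(s_i,s_j)\pmod 2\qquad(i\ne j).
\end{equation}
To obtain $Q$, place $s_i$ in the $i$-th face of $M$, and let $\delta_i+1$ be the least label of that face. Join each corner to the next corner of smaller label in its face, or to $s_i$ if there is none, and erase the edges of $M$. If $E_i$ is the set of edges drawn in face $i$, and $e\in E_i$ is drawn from the corner $c$, then
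\begin{equation}\label{eq:tile}
\ell(c)-1=d(e,s_i)+\delta_i=\min_j\big(d(e,s_j)+\delta_j\big).
\end{equation}
\end{prop}

The construction commutes with isomorphisms, so marking corners of $M$ amounts to marking edges of $Q$.

\medskip\noindent{\bf One-face maps.}
Let $L_g(z)=\sum_n\lambda_g(n)z^n$ count rooted labelled one-face maps of genus $g$ by edges. The case $k=1$ of Proposition~\ref{prop:bij}, due to Marcus and Schaeffer (see~\cite{CMS}), gives $2\lambda_g(n)=(n+2-2g)m_g(n)$. Put $\rho=\sqrt{1-12z}$. Labelled plane trees satisfy $L_0=1+3zL_0^2$, whence
\begin{equation}\label{eq:L0}
1-6zL_0=\rho,\qquad zL_0^2\big|_{z=1/12}=\tfrac13 .
\end{equation}
By~\cite{BC86,BC91}, each $L_g$ is algebraic with $1/12$ as its only dominant singularity. In accordance with~\eqref{eq:mgn},
\begin{equation}\label{eq:Lg}
L_g(z)\sim2^{1-5g}\tau_g\,\rho^{1-5g}\qquad(z\to\tfrac1{12},\ g\ge1).
\end{equation}

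\subsection{The decomposition equation and proof of Theorem~\ref{thm:main}}

For $\epsilon\in\mathbb Z$, let $A_\epsilon(z)$ count by edges the labelled maps of genus $g$ with two numbered faces and a marked corner $c_i$ in face $i$, such that $\ell(c_2)-\ell(c_1)=\epsilon$. For large $n$ set
\[
\alpha_\epsilon=\alpha_\epsilon(n)=\frac{[z^n]A_\epsilon(z)}{n^3m_g(n)} .
\]
In $\qq_n$, choose two vertices $s_1,s_2$ and two edges $e_1,e_2$, uniformly and independently, and put
\[
\Delta_1=d(s_1,e_2)-d(s_1,e_1),\qquad \Delta_2=d(s_2,e_1)-d(s_2,e_2),\qquad P_n=\PP(\Delta_1>0,\ \Delta_2>0).
\]
The next lemma is proved in Section~\ref{sec:II}.

\begin{lemma}\label{lem:pair}
For each $\epsilon\in\mathbb Z$ we have $\alpha_\epsilon+\alpha_{\epsilon+1}=P_n+o(1)$. Along $\mathcal N$, $P_n\to\EE[\XX_g(1-\XX_g)]$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Following~\cite{Ch19}, delete the root edge of a labelled one-face map of genus $g+1$, and mark the two corners where it was attached. What remains is either a pair of one-face maps or a two-face map of genus $g$. Hence
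\[
L_{g+1}=3z\sum_{h=0}^{g+1}L_hL_{g+1-h}+z(A_{-1}+A_0+A_1).
\]
With $b=\tau_{g+1}-\frac12\sum_{h=1}^g\tau_h\tau_{g+1-h}$, equations~\eqref{eq:L0} and~\eqref{eq:Lg} give
\[
z(A_{-1}+A_0+A_1)=\rho L_{g+1}-3z\sum_{h=1}^{g}L_hL_{g+1-h}=\big(2^{-4-5g}b+o(1)\big)\rho^{-5g-3}.
\]
By the transfer theorem~\cite[Chapter~VI]{FS} and~\eqref{eq:mgn},
\begin{equation}\label{eq:sigma}
\alpha_{-1}+\alpha_0+\alpha_1\longrightarrow\sigma:=\frac{12\cdot2^{-4-5g}\,b}{t_g\,\Gamma(\frac{5g+3}2)}=\frac{3b}{4(5g+1)(5g-1)\tau_g}.
\end{equation}

We claim that $\alpha_0$ and $\alpha_1$ both tend to $\sigma/3$. Take a map counted by $A_{\epsilon-1}+A_\epsilon+A_{\epsilon+1}$. Insert in $c_2$ a pendant edge whose free end has label $\ell(c_1)+\epsilon$. Graft two labelled plane trees, possibly without edges, on this end, and move the mark $c_2$ to the corner between them. The result is counted by $A_\epsilon$. The operation is injective, because a two-face map contains a cycle, and the new edge is the first edge on the way from the new $c_2$ to any cycle. Thus, coefficient by coefficient,
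\[
A_\epsilon\ \ge\ zL_0^2\,(A_{\epsilon-1}+A_\epsilon+A_{\epsilon+1}).
\]
Since $m_g(n-j)/m_g(n)\to12^{-j}$ for each $j$, Fatou's lemma and~\eqref{eq:L0} yield
\begin{equation}\label{eq:super}
\liminf\alpha_\epsilon\ \ge\ \tfrac13\liminf(\alpha_{\epsilon-1}+\alpha_\epsilon+\alpha_{\epsilon+1}).
\end{equation}
For $\epsilon=0$ this reads $\liminf\alpha_0\ge\sigma/3$. By Lemma~\ref{lem:pair} we have $\alpha_{\epsilon+2}=\alpha_\epsilon+o(1)$, so
\[
\alpha_0+2\alpha_1=\sigma+o(1),\qquad \alpha_0+\alpha_1+\alpha_2=\tfrac32\alpha_0+\tfrac12\sigma+o(1).
\]
The second relation and~\eqref{eq:super} give $\liminf\alpha_1\ge\sigma/3$. The first then forces both $\alpha_0$ and $\alpha_1$ to tend to $\sigma/3$, as claimed.

By Lemma~\ref{lem:pair} again, $\EE[\XX_g(1-\XX_g)]=2\sigma/3$. In view of~\eqref{eq:sigma}, this is the theorem.
\end{proof}

\subsection{Remaining proofs, I: ties and random points}

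That three points of equal label can be traded for a handle is an idea from~\cite{Ch10}. We need only a crude form of it.

\begin{lemma}\label{lem:ties}
Let $s$ be a vertex and $e,e'$ two edges of $\qq_n$, chosen uniformly and independently. There is a constant $C_g$ such that for all $R\ge0$,
\[
\PP\big(|d(s,e)-d(s,e')|\le R\big)\le C_g\,(R+1)\,n^{-1/4}.
\]
\end{lemma}

\begin{proof}
Take a rooted labelled one-face map of genus $g$ with $n$ edges, and corners $c_1,c_2,c_3$ of the same label. Repetitions are allowed; when a corner has been subdivided we use its first part. Add a vertex $w$ with that label and join it to $c_1$ and $c_2$. There are now two faces, and $w$ has a corner in each. Join $c_3$ to the corner of $w$ in the face not containing $c_3$. This merges the faces, and gives a rooted labelled one-face map of genus $g+1$ with $n+3$ edges.

The three new edges lie on cycles, so $w$ has degree $3$ in the graph obtained by repeatedly deleting leaves. In that graph all degrees are at least $2$, and $\sum_v(\deg v-2)=4g+2$ by Euler's formula. There are thus at most $4g+2$ candidates for $w$. Knowing $w$ and the order of its edges, we recover the initial data. The construction is therefore at most $6(4g+2)$-to-one.

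Let $\pi_h$ be the proportion of edges of $\qq_n$ at distance $h$ from $s$. By~\eqref{eq:tile} with $k=1$, edges at equal distance from $s$ correspond to corners of equal label. Hence, by~\eqref{eq:mgn},
\[
\EE\sum_h\pi_h^3\le\frac{6(4g+2)\,\lambda_{g+1}(n+3)}{(2n)^3\,\lambda_g(n)}=O(n^{-1/2}).
\]
For each $j\in\mathbb Z$, the Cauchy--Schwarz inequality and $\sum_h\pi_h=1$ now give
\[
\PP\big(d(s,e')-d(s,e)=j\big)=\EE\sum_h\pi_h\pi_{h+j}\le\EE\sum_h\pi_h^2\le\Big(\EE\sum_h\pi_h^3\Big)^{1/2}.
\]
Sum over $|j|\le R$.
\end{proof}

\begin{lemma}\label{lem:sample}
Given $\qq_n$, let $x_1,\dots,x_j$ be independent, each being a uniform vertex or a uniform edge. Given $\qq_\infty$, let $v_1,v_2,\dots$ be independent with law $\mu_\infty$. Along $\mathcal N$, the matrix $(n^{-1/4}d(x_a,x_b))_{a,b\le j}$ converges in law to $(d_\infty(v_a,v_b))_{a,b\le j}$. Moreover $d_\infty(v_1,v_2)\ne d_\infty(v_1,v_3)$ almost surely.
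\end{lemma}

\begin{proof}
For vertices, the convergence is the standard fact that the law of the distance matrix of a finite sample is GHP-continuous (it follows from the coupling in~\cite[Proposition~6]{Mi}).

Edges are reduced to vertices by means of spanning trees, as in~\cite{Ch19}. Colour the vertices black and white. The black diagonals of the faces form a map, whose dual is formed by the white diagonals. Choose a spanning tree of the first. A tree does not separate the surface, so the dual has a spanning tree that does not cross it. Root both trees and send each non-root vertex to the face containing its parent edge. This matches all vertices but two with distinct incident faces. Next, orient the edges from black to white and give each one to the face on its left. Every face receives two edges. Thus $n-2g$ vertices are matched with disjoint pairs of edges, each within distance $1$ of its vertex. So a uniform edge and a uniform vertex can be coupled to be within distance $1$ with probability $1-O(1/n)$.

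Finally, Lemma~\ref{lem:ties} and the portmanteau theorem give $\PP(|d_\infty(v_1,v_2)-d_\infty(v_1,v_3)|<\eta)\le C_g\eta$ for every $\eta>0$.
\end{proof}

\subsection{Remaining proofs, II: Lemma~\ref{lem:pair}}\label{sec:II}

Consider the tuples $(Q,s_1,s_2,e_1,e_2)$ formed by an unrooted bipartite quadrangulation of genus $g$ with $n$ faces, two vertices and two edges. An automorphism fixing $s_1$ preserves colours, so each tuple has exactly two rootings at $e_1$. The number of tuples is therefore
\[
\tfrac12\,m_g(n)\cdot2n\cdot(n+2-2g)^2\sim n^3m_g(n),
\]
and a uniform tuple has the law used to define $P_n$.

Given a tuple, set $\delta_1=0$. There is exactly one integer $\delta_2\equiv d(s_1,s_2)\pmod2$ for which
\[
\eta:=d(e_2,s_2)+\delta_2-d(e_1,s_1)\in\{\epsilon,\epsilon+1\}.
\]
Call the tuple \emph{good} if $|\delta_2|<d(s_1,s_2)$, $e_1\in E_1$ and $e_2\in E_2$. By Proposition~\ref{prop:bij}, the number of good tuples is $[z^n](A_\epsilon+A_{\epsilon+1})$. Now
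\[
d(e_2,s_1)-d(e_2,s_2)-\delta_2=\Delta_1-\eta,\qquad d(e_1,s_2)+\delta_2-d(e_1,s_1)=\Delta_2+\eta .
\]
If the tuple is good, both quantities are nonnegative by~\eqref{eq:tile}. Conversely, suppose both are positive. The triangle inequality gives $|\delta_2|<d(s_1,s_2)$, and~\eqref{eq:tile} excludes $e_2\in E_1$ and $e_1\in E_2$, so the tuple is good.

Hence, when $|\Delta_1|$ and $|\Delta_2|$ both exceed $|\epsilon|+1$, the tuple is good if and only if $\Delta_1>0$ and $\Delta_2>0$. By Lemma~\ref{lem:ties}, the other tuples form a proportion $O(n^{-1/4})$. This proves $\alpha_\epsilon+\alpha_{\epsilon+1}=P_n+o(1)$.

By Lemma~\ref{lem:sample} applied to $(e_1,e_2,s_1,s_2)$, along $\mathcal N$,
\[
P_n\longrightarrow\PP\big(d_\infty(v_3,v_1)<d_\infty(v_3,v_2),\ d_\infty(v_4,v_2)<d_\infty(v_4,v_1)\big).
\]
Given $(\qq_\infty,v_1,v_2)$, the two events are independent. As there are no ties, their probabilities are $\XX_g$ and $1-\XX_g$. This proves Lemma~\ref{lem:pair} and completes the proof of Theorem~\ref{thm:main}.\qed

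\section{Any number of marked points (proof of Theorem~\ref{thm:dir})}\label{sec:k}

From the previous section we use only Proposition~\ref{prop:bij} and Lemma~\ref{lem:sample}. The point is that uniformity holds exactly, at finite size, when the sources are leaves (vertices of degree one).

\subsection{An exact formula}

For $n,k\ge1$, let $\mathcal W_{g,n,k}$ be the set of unrooted bipartite quadrangulations of genus $g$ with $n+k$ faces and $k$ distinct marked leaves $s_1,\dots,s_k$ of the same colour, say black. Give all the $s_i$ the delay $-1$. By Proposition~\ref{prop:bij}, these objects correspond to the labelled maps of genus $g$ with $n+k$ edges and $k$ numbered faces in which
\begin{equation}\label{eq:star}
\text{all labels are nonnegative, and each face has exactly one corner of label $0$.}
\end{equation}
Face $i$ has degree $|E_i|$. This degree is at least $2$: by~\eqref{eq:star}, a loop at a vertex of label $0$ would have a face of degree one on both sides, and would be the whole map. So the integers $r_i=|E_i|-2$ are nonnegative, with sum $2n$. Let $w_g(r_1,\dots,r_k)$ be the number of elements of $\mathcal W_{g,n,k}$ with given $r_i$.

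\begin{prop}\label{prop:exact}
For all $r_1,\dots,r_k\ge0$ with sum $2n$, we have $w_g(r_1,\dots,r_k)=(k-1)!\,w_g(2n)$.
\end{prop}

We encode the labels as block indices of a Gaussian matrix. Fix $N\ge1$ and let $T=2n+2$. Let $\mathcal H$ be the real vector space of Hermitian matrices $H=(H_{st})_{1\le s,t\le T}$, made of $N\times N$ blocks, with $H_{st}=0$ for $|s-t|>1$. Its inner product is $\tr(HH')$. Write $B_t=H_{t+1,t}$ for $1\le t<T$, let $B_0$ be one more complex $N\times N$ matrix, and put
\[
p_r=\tr\big(B_0^*\,(H^r)_{11}\,B_0\big),\qquad r\ge0 .
\]
Give $(H,B_0)$ the Gaussian law with density proportional to $e^{-W}$, where $W=\frac12\tr H^2+p_0$.

Think of $B_0$ and $B_0^*$ as blocks in positions $(1,0)$ and $(0,1)$. Then $p_r$ is a sum of traces of products of blocks. The sum runs over the ways to label the corners of an $(r+2)$-gon, with increments in $\{-1,0,1\}$, so that the first corner has label $0$ and the others have labels in $[1,T]$. For $r\le2n$ the bound $T$ is never reached. The product of entry $(a,b)$ of block $(s,t)$ with entry $(b,a)$ of block $(t,s)$ has mean $1$, and all other products of two entries have mean $0$. So Wick's formula (see~\cite[Chapter~3]{LZ}) writes $\EE[p_{r_1}\cdots p_{r_k}]$ as a sum over the oriented gluings of $k$ such polygons that respect labels, with a factor $N$ per vertex. The joint cumulant $\kappa$ retains the connected gluings, which are the maps satisfying~\eqref{eq:star}. Each map occurs once, since its corners of label $0$ locate the first corners of the polygons. By Euler's formula, when $r_1+\dots+r_k=2n$,
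\begin{equation}\label{eq:wick}
\kappa(p_{r_1},\dots,p_{r_k})=\sum_{g\ge0}w_g(r_1,\dots,r_k)\,N^{n+2-2g}.
\end{equation}

\begin{lemma}\label{lem:ibp}
If $0\le r\le2n$ and $\Phi$ is a polynomial in $p_0,\dots,p_{2n}$, then
\[
\EE[p_r\Phi]=\EE[p_r]\,\EE[\Phi]+\sum_j\EE\Big[p_{j+r}\frac{\partial\Phi}{\partial p_j}\Big].
\]
\end{lemma}

\begin{proof}
Let $F=H^r$, and let $K$ be the anti-Hermitian matrix with blocks $K_{st}=\frac12\sgn(s-t)F_{st}$. We integrate by parts along the polynomial vector field
\[
\dot H=HK-KH,\qquad \dot B_0=\tfrac12F_{11}B_0 .
\]

\emph{The field is tangent to $\mathcal H$.} The matrix $\dot H$ is Hermitian, and
\[
2\dot H_{st}=\sum_u\big(\sgn(u-t)H_{su}F_{ut}-\sgn(s-u)F_{su}H_{ut}\big).
\]
If $s\ge t+2$, the signs in all nonzero terms equal $1$, so $2\dot H_{st}=(HF-FH)_{st}=0$. If $s=t+1$, just two terms of this vanishing commutator are missing. Together with the case $s=t$, this gives
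\begin{equation}\label{eq:field}
\begin{aligned}
2\dot B_t&=F_{t+1,t+1}B_t-B_tF_{tt}\qquad(1\le t<T),\\
2\dot H_{tt}&=B_t^*F_{t+1,t}+F_{t,t+1}B_t-B_{t-1}F_{t-1,t}-F_{t,t-1}B_{t-1}^*,
\end{aligned}
\end{equation}
where terms in which $F$ has an index outside $[1,T]$ are omitted.

\emph{Its action on $p_j$.} The derivative of $(H^j)_{11}$ is
\[
(H^jK-KH^j)_{11}=(H^{j+r})_{11}-\tfrac12(H^j)_{11}F_{11}-\tfrac12F_{11}(H^j)_{11}.
\]
In $\dot p_j$, the motion of $B_0$ cancels the last two terms. Hence $\dot p_j=p_{j+r}$. As $\tr H^2$ is conserved, $\dot W=p_r$.

\emph{Its divergence.} The right-hand sides of~\eqref{eq:field} involve only the block tridiagonal part of $F$, which is the gradient on $\mathcal H$ of $\Psi=\tr H^{r+1}/(r+1)$. So~\eqref{eq:field} reads $\dot H=J_H\nabla\Psi$, where $J_H$ is a linear operator on $\mathcal H$. This operator is antisymmetric. Indeed, for $U,V\in\mathcal H$, the off-diagonal blocks contribute
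\[
\beta(U,V)=\sum_{t=1}^{T-1}\operatorname{Re}\tr\big(U_{t,t+1}(V_{t+1,t+1}B_t-B_tV_{tt})\big)
\]
to $\tr(U\,J_HV)$, and the diagonal blocks contribute $-\beta(V,U)$. The dependence of $F$ on $H$ adds to the divergence the trace of $J_H\circ\operatorname{Hess}\Psi$, which is zero because the Hessian is symmetric.

We may therefore treat $F$ as constant. Then $\dot H_{tt}$ does not depend on $H_{tt}$. The linear map $B_t\mapsto\dot B_t$ has real trace $N(\tr F_{t+1,t+1}-\tr F_{tt})$ for $t\ge1$, and $N\tr F_{11}$ for $t=0$. The sum telescopes, and the divergence is $N\tr F_{TT}$.

Integration by parts now gives
\[
\EE[p_r\Phi]=\EE[\dot W\Phi]=\EE[\dot\Phi]+\EE[N\tr(F_{TT})\,\Phi].
\]
The function $\Phi$ involves only blocks with indices at most $n+1$, and $F_{TT}$ only blocks with indices at least $n+2$. So they are independent. Taking $\Phi=1$ shows that $\EE[N\tr F_{TT}]=\EE[p_r]$, and the lemma follows.
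\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:exact}]
Let $k\ge2$ and $\Phi=\exp(\sum_{i=2}^ky_ip_{r_i})$, a formal series in the $y_i$. Applying Lemma~\ref{lem:ibp} to each coefficient, we get
\[
\frac{\EE[p_{r_1}\Phi]}{\EE[\Phi]}=\EE[p_{r_1}]+\sum_{i=2}^ky_i\,\frac{\EE[p_{r_i+r_1}\Phi]}{\EE[\Phi]} .
\]
Extracting the coefficient of $y_2\cdots y_k$ gives
\[
\kappa(p_{r_1},\dots,p_{r_k})=\sum_{i=2}^k\kappa(p_{r_2},\dots,p_{r_i+r_1},\dots,p_{r_k}).
\]
By induction on $k$,
\begin{equation}\label{eq:cum}
\kappa(p_{r_1},\dots,p_{r_k})=(k-1)!\,\EE[p_{2n}].
\end{equation}
This holds for every $N$, so we may compare the coefficients of $N^{n+2-2g}$ using~\eqref{eq:wick}.
\end{proof}

\subsection{Passing to the limit}

Let $\widehat\qq_n$ be uniform in $\mathcal W_{g,n,k}$. By Proposition~\ref{prop:exact}, its vector $(|E_i|-2)_{i\le k}$ is uniform among the $k$-tuples of nonnegative integers with sum $2n$. Hence $(|E_i|/(2n+2k))_{i\le k}$ converges in law to Dirichlet$(1,\dots,1)$. It remains to identify the limit with the Vorono\"i masses.

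To \emph{insert a leaf} in an edge of a bicoloured quadrangulation, double the edge and, inside the resulting digon, attach a pendant edge to its white end. This adds one face of degree four and preserves the distances between old vertices. Start from a rooted bipartite quadrangulation with $n$ faces, with its root vertex coloured white. Insert $s_1$ in the root edge. Then, for $i=2,\dots,k$, insert $s_i$ in one of the $2n+i-1$ edges not incident to $s_1,\dots,s_{i-1}$.

Each element of $\mathcal W_{g,n,k}$ arises exactly once in this way. Indeed, in the face around a black leaf, the two sides not incident to the leaf belong to distinct edges, unless that face is the only one. So the face can be collapsed, and the resulting edge touches none of the other marked leaves.

We can thus build $\widehat\qq_n$ from $\qq_n$ by uniform insertions. Let $x_1,\dots,x_j$ be independent uniform edges of $\widehat\qq_n$. The $k$ insertion edges and $x_1,\dots,x_j$ can be coupled to coincide, with probability $1-O(1/n)$, with $k+j$ independent uniform edges of $\qq_n$. By Lemma~\ref{lem:sample}, the rescaled distances between $s_1,\dots,s_k,x_1,\dots,x_j$ converge in law along $\mathcal N$ to those between $v_1,\dots,v_{k+j}$.

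By~\eqref{eq:tile}, an edge of $E_i$ is at least as close to $s_i$ as to any other source, and an edge strictly closest to $s_i$ lies in $E_i$. The limit has no ties. So for all $i_1,\dots,i_j\in\{1,\dots,k\}$, along $\mathcal N$,
\[
\EE\prod_{a=1}^j\frac{|E_{i_a}|}{2n+2k}=\PP\big(x_a\in E_{i_a}\text{ for all }a\big)\longrightarrow\EE\prod_{a=1}^j\YY_g^{(i_a:k)} .
\]
A law on $[0,1]^k$ is determined by its moments, and Theorem~\ref{thm:dir} follows.\qed

\section{A comment on the Toda lattice}\label{sec:comment}

The vector field in Lemma~\ref{lem:ibp} is a block version of the $r$-th flow of the open Toda lattice~\cite{Mo}, and the antisymmetry of $J_H$ reflects its Hamiltonian structure. Tridiagonal matrices with independent entries describe this lattice in thermal equilibrium~\cite{Sp}. Nakano, Trinh and Trinh~\cite{NTT} showed, through beta ensembles, that the spectral measure of such a matrix on the half-line is a Dirichlet process. The case $N=1$ of~\eqref{eq:cum} also follows from their theorem, but all values of $N$ are needed to separate the genera. Scalar tridiagonal models have been related to labelled maps in~\cite{AAM,Bu}.

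None of these results is used above. The proof of Proposition~\ref{prop:exact} is nevertheless not bijective, and it would be interesting to find a bijection that moves one edge from $E_i$ to $E_j$.

\end{document}
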